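\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{cl}[thm]{Claim}
\newtheorem{setup}[thm]{}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\N}{N}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Supp}{Supp}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathbb G}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
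\newcommand{\Kb}{\overline K}
\newcommand{\step}[1]{\par\medskip\noindent{\bf Step #1.}}

\title[Small points of bounded local degree]{Points of small arithmetic degree and bounded local degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a surjective endomorphism of a projective variety over a number field. The sAND Conjecture of Matsuzawa, Meng, Shibata and Zhang says that the points of bounded degree whose arithmetic degree is less than the dynamical degree $\delta_f$ are not Zariski dense. We prove a stronger statement, in which only the local degrees above one place are bounded, whenever $\delta_f$ is not an algebraic unit. There is no hypothesis on the dimension or the singularities. The same statement holds for all endomorphisms of degree greater than one of projective threefolds, and in every case of their main theorem. For non-unit $\delta_f$ we also describe the points of small arithmetic degree over the compositum of all extensions of bounded degree, and show that the relative sAND Conjecture is equivalent to the Uniform Boundedness Conjecture of Morton and Silverman. The sAND Conjecture itself is reduced to automorphisms of smooth varieties.
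\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a projective variety over a number field $K$, with a surjective endomorphism $f$, an ample divisor $H$ and an associated height $h_H\ge1$. The growth of degrees and of heights under iteration is measured by the first {\it dynamical degree} and the {\it arithmetic degree}
$$\delta_f=\lim_{j\to\infty}\big((f^j)^*H\cdot H^{\dim X-1}\big)^{1/j},\qquad
\alpha_f(x)=\lim_{j\to\infty}h_H(f^j(x))^{1/j}.$$
One always has $\alpha_f(x)\le\delta_f$. Put
$$Z_f=\{x\in X(\Kb)\mid\alpha_f(x)<\delta_f\},\qquad Z_f(d)=\{x\in Z_f\mid[K(x):K]\le d\}.$$
The Kawaguchi--Silverman Conjecture (KSC) \cite{KS16} says that $Z_f$ contains no Zariski dense orbit. Matsuzawa, Meng, Shibata and Zhang proposed to control all orbits of bounded degree at once.

\begin{conj}[{sAND, \cite[Conjecture 1.3]{MMSZ23}}]\label{conj}
For every $d>0$, the set $Z_f(d)$ is not Zariski dense in $X_{\Kb}$.
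\end{conj}

Unlike KSC, this has content when $f$ has no dense orbit. For example, it includes a uniform bound on torsion points in complete families of abelian varieties. We shall work with larger sets of points, to which Northcott's theorem does not apply.

\begin{defn}
For a finite place $v$ of $K$, set
$$Z_f(v,d)=\{x\in Z_f\mid[K(x)_w:K_v]\le d\text{ for every place }w\mid v\}.$$
We say that $f$ satisfies {\it local sAND} if, for all but finitely many $v$, the set $Z_f(v,d)$ is non-dense for every $d>0$.
\end{defn}

Since $Z_f(d)\subseteq Z_f(v,d)$, local sAND implies Conjecture \ref{conj}. Some places have to be excluded: all iterated preimages of $0$ under $z\mapsto(z^p-z)/p$ are totally $p$-adic. Our main result is the following.

\begin{thm}\label{ThmA}
A surjective endomorphism $f$ of a projective variety $X$ satisfies local sAND, and hence Conjecture \ref{conj}, in each of the following cases.
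\begin{itemize}
\item[(1)] $\delta_f$ is not an algebraic unit. This holds if $f$ is int-amplified and $\dim X>0$, or if some power of $\delta_f$ is an integer greater than $1$.
\item[(2)] $\dim X\le2$, or $\dim X=3$ and $\deg f>1$.
\item[(3)] $X_{\Kb}$ is $\Q$-factorial klt and admits an int-amplified endomorphism.
\item[(4)] $X_{\Kb}$ is a Mori dream space, a $Q$-abelian variety or a Hyperk\"ahler variety.
\end{itemize}
\end{thm}

In (1) and (2) the singularities are arbitrary. In case (1) we can also describe the small points. Call an algebraic extension $L/K$ {\it locally small} if there are infinitely many places $v$ of $K$ with $\sup_{w\mid v}[L_w:K_v]<\infty$. The compositum of all extensions of $K$ of degree at most $d$ is an example.

\begin{thm}\label{ThmB}
Let $L/K$ be locally small.
\begin{itemize}
\item[(1)] If $\delta_f$ is not a unit, then $Z_f\cap X(L)=f^{-s}(W)\cap X(L)$ for some $s\ge0$ and some finite union $W$ of $f$-periodic subvarieties of dynamical degree less than $\delta_f$.
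\item[(2)] If $f$ is int-amplified, then $\alpha_f$ is lower semicontinuous on $X(L)$ for the Zariski topology.
\end{itemize}
\end{thm}

We do not prove Conjecture \ref{conj} in full. The next theorem isolates what is left.

\begin{thm}\label{ThmC}
Suppose that Conjecture \ref{conj} holds for automorphisms of smooth projective varieties of dimension at most $n$ over all number fields. Then it holds for every $f$ with $\dim X\le n$, and for every $f$ with $\dim X=n+1$ and $\deg f>1$. The same is true for local sAND.
\end{thm}

The relative sAND Conjecture \cite[Conjecture 7.1]{MMSZ23} concerns a projective morphism $\pi:X\to S$ of quasi-projective varieties and a surjective $f:X\to X$ with $\pi\circ f=\pi$. It again asserts that no $Z_f(d)$ is dense. The Uniform Boundedness Conjecture (UBC) \cite{MS94} bounds the number of rational preperiodic points of an endomorphism of $\PP^N$ of degree at least $2$ in terms of $N$, the degree of the map and the degree of the number field.

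\begin{thm}\label{ThmD}
UBC holds if and only if the relative sAND Conjecture holds for all $f$ such that $\delta_f$ is not an algebraic unit.
\end{thm}

\begin{rem}\
\begin{enumerate}
\item Conjecture \ref{conj} is proved in \cite[Theorem 1.5]{MMSZ23} for surfaces, for the varieties in Theorem \ref{ThmA}(4), and for those in (3) which are smooth and either rationally connected or three-dimensional. Theorem \ref{ThmA} contains all of these cases. Theorem \ref{ThmD} extends \cite[Theorem 1.8]{MMSZ23}, which treats polarized families.
\item For non-isomorphic endomorphisms of smooth threefolds, Meng and Zhang proved KSC, and proved Conjecture \ref{conj} when $f$ is weakly primitive \cite[Theorem 11.3]{MZ23}. Meng and Zhong \cite{MZg24} proved KSC for the varieties in (3). Their argument is geometric, and we do not claim the bounded degree form of (3) as new.
\end{enumerate}
\end{rem}

The proofs rest on a reduction of $f$ to three building blocks (Theorem \ref{thm_blocks}), which does not use the minimal model program. Passing to lower-dimensional quotients with the same dynamical degree, and studying the fibration defined by the preimages of the ramification divisor, are ideas of Meng and Zhang \cite{MZ23}. In Section \ref{sec_ram} we combine them with bend-and-break to make the ramification totally invariant. In Section \ref{sec_tir} we extract an algebraic group action from the resulting self-embedding of a fundamental group. Reid's theorem was applied to self-embeddings in this spirit by van Limbeek \cite{vL17}. For \'etale endomorphisms of manifolds, a reduction conditional on the minimal model conjectures is due to Nakayama and Zhang \cite{NZ09}.

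One building block is a family of abelian varieties over a projective base, with fibres that may degenerate. In Section \ref{sec_arith} we show that the endomorphism forces all the abelian fibres over an open set to have potentially good reduction outside one fixed finite set of places. Their torsion is then bounded by a local argument, as in Clark--Xarles \cite{CX08}.

\section{Preliminaries}

\begin{setup}{\bf Notation and conventions.}
\begin{itemize}
\item Geometric statements are over the algebraic closure $k$ of a finitely generated field of characteristic zero. We fix an embedding $k\subset\C$.
\item A {\it system} $(X,f)$ is a normal projective variety with a surjective, hence finite, endomorphism. We write $n=\dim X$, $f^{j*}=(f^j)^*$ and $K_X\sim f^*K_X+R_f$. A point has dynamical degree $1$.
\item $H$ is a very ample divisor, and $\deg Z=Z\cdot H^{n-1}$ for a Weil divisor $Z$. Weil divisors can be pulled back by finite, and more generally by equidimensional, surjective morphisms of normal varieties.
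\item $f^*$ is an automorphism of $\N^1(X)$ which maps the nef cone onto itself and has spectral radius $\delta_f$. By the Perron--Frobenius theorem, the largest and the smallest moduli of its eigenvalues are eigenvalues with nef eigenvectors. We write $\nu(D)$ for the numerical dimension of a nef class $D$.
\item $f$ is {\it polarized} if $f^*A\sim qA$ for an ample $A$ and an integer $q>1$. It suffices that $f^*B\equiv qB$ for a big $\R$-divisor $B$ \cite[Proposition 3.6]{MZ18}. It is {\it int-amplified} if $f^*A-A$ is ample for some ample $A$.
\item A rational function is {\it periodic} if it is fixed by $f^{j*}$ for some $j>0$.
\item We use the product formula \cite{DN11,Tru20}: if $f$ descends to $g$ under a dominant rational map, then $\delta_f$ is the maximum of $\delta_g$ and the first relative dynamical degree.
\end{itemize}
\end{setup}

\begin{defn}
A {\it reduction} of $(X,f)$ is a system obtained by finitely many of the following moves.
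\begin{itemize}
\item[(M1)] Replace $f$ by an iterate.
\item[(M2)] Pass to $(X',f')$, given an equivariant generically finite surjective morphism $X'\to X$.
\item[(M3)] Pass to $(Y,g)$, given an equivariant dominant rational map $X\dashrightarrow Y$ with $\delta_g=\delta_f$.
\end{itemize}
A system is {\it minimal} if none of its reductions has smaller dimension.
\end{defn}

Normalization is an instance of (M2), so we may start from a non-normal variety. Minimal reductions exist, and their reductions are again minimal. The dynamical degree of a reduction is a positive power of $\delta_f$.

\begin{lem}\label{lem_transfer}
Let $k=\Kb$. If a reduction of $(X,f)$ satisfies Conjecture \ref{conj} (resp.\ local sAND), then so does $f$.
\end{lem}

\begin{proof}
A finite extension of $K$ does not increase the global or local degree of a point, so we may assume that everything is defined over $K$. By \cite[Lemmas 2.3, 2.6 and 2.8]{MMSZ23}, we have $Z_f=Z_{f^j}$, and an equivariant surjective morphism $\pi:X'\to X$ satisfies $\alpha_{f'}\ge\alpha_f\circ\pi$. If $\pi$ is generically finite, equality holds outside the curves contracted by $\pi$.

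For (M2), over a dense open subset of $X$ the preimage of $Z_f(v,d)$ therefore lies in $Z_{f'}(v,d\deg\pi)$. For (M3), the same facts applied to the graph show that on a dense open subset $Z_f(v,d)$ maps into $Z_g(v,d)$. The sets $Z_f(d)$ are treated in the same way.
\end{proof}

The next construction is the Chow reduction (cf.~\cite{Nak10}).

\begin{lem}\label{lem_model}
Let $(X,f)$ be a system, and let $E\supseteq k$ be a subfield of $k(X)$, algebraically closed in $k(X)$, with $f^*E\subseteq E$. Then there are equivariant morphisms of systems $\sigma:(X',f')\to(X,f)$ and $\pi:(X',f')\to(Y,g)$ such that $\sigma$ is birational, $\pi$ is surjective and equidimensional, $k(Y)=E$, and $\sigma$ is finite on the fibres of $\pi$.
\end{lem}

\begin{proof}
The closures of the general fibres of the rational map defined by $E$ form a family of cycles on $X$. Let $Y$ be the normalization of its closure in the Chow variety, and let $c(y)$ be the cycle attached to $y\in Y$. The induced rational map $g$ satisfies $f_*c(y)=e\,c(g(y))$ for a fixed integer $e>0$ and general $y$. The relation $f_*c(y)=e\,c(y')$ is closed, and for given $y$ it has finitely many solutions $y'$. So the graph of $g$ is finite and birational over $Y$, and $g$ is a morphism.

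Let $X'$ be the normalization of the graph of $X\dashrightarrow Y$. This graph is stable under $f\times g$, and its fibre over $y$ lies in $\Supp c(y)$.
\end{proof}

\begin{lem}\label{lem_cl}
Let $(X,f)$ be a system.
\begin{itemize}
\item[(1)] Some nonzero polynomial in $f^*$ with integer coefficients annihilates the Weil class group $\Cl(X)$.
\item[(2)] Suppose that $\delta_f=q>1$ is an integer and that $f^*Z\sim qZ$. Suppose also that $Z\sim Z_1-Z_2$, with $Z_i$ effective and $\deg f^{j*}Z_i=o(q^j)$. Then $Z\sim_\Q0$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\widetilde X\to X$ be a resolution. The abelian variety $P=\Pic^0(\widetilde X)$ embeds in $\Cl(X)$ with finitely generated quotient, and $f^*$ acts on $P$ as an endomorphism of abelian varieties. This gives (1).

An effective divisor of degree $e$ is bounded above by a member of $|eH|$. So the class of its strict transform, and hence its class in $(\Cl(X)/P)_\R$, has norm $O(e)$. In (2) we get $q^j[Z]=o(q^j)$, so a multiple of $Z$ lies in $P$.

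It remains to see that $f^*-q$ has finite kernel on $P$. Let $\omega\ne0$ be a holomorphic $1$-form on $\widetilde X_\C$ with $f^*\omega=a\omega$. For a very general complete intersection curve $C$,
$$0<|a|^{2j}\int_C\sqrt{-1}\,\omega\wedge\overline\omega=\int_{f^j_*C}\sqrt{-1}\,\omega\wedge\overline\omega=O(f^{j*}H\cdot C).$$
Thus $|a|^2\le q$, and $q$ is not an eigenvalue of $f^*$ on $H^1(\widetilde X_\C,\C)$.
\end{proof}

We shall use three results on fundamental groups.

\begin{thm}[{\cite[Section 1]{Rei14}, based on \cite{GW10}}]\label{thm_reid}
Let $\Pi$ be a topologically finitely generated profinite group, and let $\varphi$ be a continuous injective endomorphism with open image. Put $N=\{x\mid\varphi^j(x)\to1\}$ and $Q=\bigcap_j\varphi^j(\Pi)$. Then $N$ is a closed normal subgroup, $\varphi(Q)=Q$, and $\Pi=N\rtimes Q$. Moreover, $N$ is open in a direct product of a soluble profinite group of finite exponent and finitely many torsion-free nilpotent pro-$p$ Lie groups, for various primes $p$.
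\end{thm}

A representation of $\pi_1(Y)$ is {\it big} if it has infinite image on the normalization of every positive-dimensional closed subvariety through a very general point of $Y$.

\begin{thm}[{\cite[Corollary B]{CDY22}}]\label{thm_cdy}
Let $U$ be a smooth complex quasi-projective variety, and let $\tau$ be a Zariski dense representation of $\pi_1(U)$ in a non-trivial connected semisimple complex group. After a finite \'etale cover and a proper birational modification of $U$, there is a dominant morphism to a positive-dimensional normal quasi-projective variety $Y$ of log general type such that $\tau$ is the pullback of a big representation of $\pi_1(Y)$.
\end{thm}

\begin{thm}[{\cite[Theorem 1]{KL81}}]\label{thm_kl}
Let $U$ be a smooth geometrically connected variety over a finitely generated field of characteristic zero. Then its geometric fundamental group has finite image in the abelianization of its arithmetic fundamental group.
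\end{thm}

\section{The ramification divisor of a minimal system}\label{sec_ram}

In this section we prove:

\begin{prop}\label{prop_ram}
Let $(X,f)$ be minimal with $\delta_f>1$, and suppose that no iterate of $f$ is polarized. Then $\Supp R_f$ lies in a reduced divisor $\Sigma$ with $f^{-1}(\Sigma)=\Sigma$.
\end{prop}

We need two lemmas.

\begin{lem}\label{lem_nu}
Let $\pi:(X,f)\to(Y,g)$ be an equivariant surjective morphism of systems with irreducible general fibre $F$ and with $\delta_g<\delta_f$. If $D$ is nef and $f^*D\equiv\delta_fD$, then $\nu(D|_F)=\nu(D)$.
\end{lem}

\begin{proof}
We may assume that $e=\dim Y>0$. Put $s=\nu(D|_F)$ and $m=n-s\ge e$. Let $P=\pi^*A$ with $A$ ample. For nef classes $L$ and $M$ we have
$$(D^sL^m)(D^{s+1}M^{m-1})\le m\,(D^{s+1}L^{m-1})(D^sLM^{m-1}).$$
Indeed, for $D$ ample and rational this follows from Siu's inequality \cite[Theorem 2.2.15]{Laz04} on a complete intersection representing a multiple of $D^s$. The general case follows by continuity.

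Take $L=P+\varepsilon H$. Then $D^sL^m\ge\varepsilon^{m-e}D^sP^eH^{m-e}$, and the last intersection number is positive. Also $D^{s+1}L^{m-1}=O(\varepsilon^{m-e})$, since every term containing $D^{s+1}P^e$ vanishes. Letting $\varepsilon\to0$, we find a constant $c$ such that
$$D^{s+1}M^{m-1}\le c\,D^sPM^{m-1}\quad\text{for all nef }M.$$
Take $M=(f^{j*})^{-1}H$ and pull back by $f^j$. This gives
$$\delta_f^j\,D^{s+1}H^{m-1}\le c\,D^s\cdot\pi^*g^{j*}A\cdot H^{m-1}.$$
As $\delta_g<\delta_f$, we conclude that $D^{s+1}H^{m-1}=0$.
\end{proof}

By a {\it test curve} we mean a cycle $\Gamma=f^j_*(H_1\cdots H_{n-1})$, where $j\ge0$ and the $H_i$ are ample $\Q$-divisors. For a Weil divisor $Z$ we put $Z\cdot\Gamma=f^{j*}Z\cdot H_1\cdots H_{n-1}$.

\begin{lem}\label{lem_bb}
Let $M\not\equiv0$ be a nef eigenvector of $f^*$. Suppose that there are test curves $\Gamma_i$ with
$$-K_X\cdot\Gamma_i>0,\qquad H\cdot\Gamma_i=O(-K_X\cdot\Gamma_i),\qquad M\cdot\Gamma_i=o(-K_X\cdot\Gamma_i).$$
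Then there is a field $E$ as in Lemma \ref{lem_model} such that $0<\dim Y<n$ and $\sigma^*M$ is numerically trivial on the general fibre of $\pi$.
\end{lem}

\begin{proof}
A multiple of $\Gamma_i$ is represented by morphisms from smooth projective curves to $X\setminus\Sing X$ whose images cover a dense open set. Fix $a>0$. By the Miyaoka--Mori theorem \cite[II.5.8]{Kol96}, a general point lies on a rational curve $C$ with
$$(aM+H)\cdot C\le2n\,\frac{(aM+H)\cdot\Gamma_i}{-K_X\cdot\Gamma_i}.$$
For large $i$ the right side is at most a constant $c$ independent of $a$. Curves with $H\cdot C\le c$ form finitely many families. So if $a$ is large, then $M\cdot C=0$. We obtain a proper covering family $\mathcal C$ of connected curves with rational components. All these components are $M$-trivial, because $M$ is nef.

Let $\pi_j$ be the quotient of $X$ by chains of curves from $\mathcal C,f(\mathcal C),\dots,f^j(\mathcal C)$ \cite[IV.4.16]{Kol96}. It is a rational map whose general fibres are complete equivalence classes. The $1$-cycles on such a fibre are generated, up to numerical equivalence and over $\Q$, by components of these curves \cite[IV.3.13.3]{Kol96}. Thus $M$ is numerically trivial on the general fibre, which in particular is not $X$. The $\pi_j$ stabilize for dimension reasons, and $f$ maps general fibres of $\pi_j$ into fibres of $\pi_{j+1}$. Take for $E$ the function field of the stable quotient.
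\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_ram}]
Write $R=R_f$. Choose a nef $D\not\equiv0$ with $f^*D\equiv\delta_fD$, and put $\nu=\nu(D)\ge1$. If $\nu=n$, then $\delta_f^n=\deg f$ and $f^n$ is polarized. So $\nu<n$. For a Weil divisor $Z$ put
$$\lambda(Z)=Z\cdot D^\nu\cdot H^{n-\nu-1}.$$
This is non-negative if $Z$ is effective, and positive if $Z$ is ample.

\step1 {\it We have $\lambda(f^{j*}R)\to0$.}

Suppose that $\lambda(f^{j*}K_X)<0$ for some $j$. Apply Lemma \ref{lem_bb} with $M=D$ and $\Gamma_i=f^j_*(D_i^\nu H^{n-\nu-1})$, where the $D_i$ are ample and tend to $D$. We get a quotient $(Y,g)$ of smaller dimension, with $D$ trivial on the general fibre. Lemma \ref{lem_nu} forces $\delta_g=\delta_f$, contrary to minimality. Hence $\lambda(f^{j*}K_X)\ge0$ for all $j$. The formula
\begin{equation}\label{eq_ram}
K_X-f^{j*}K_X\sim\sum_{i<j}f^{i*}R
\end{equation}
now gives $\sum_i\lambda(f^{i*}R)\le\lambda(K_X)$.

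\step2 {\it Let $E$ be any field as in Lemma \ref{lem_model} with $0<e=\dim Y<n$, and let $A$ be very ample on $Y$. Then $\lambda(f^{j*}\sigma_*\pi^*A)$ is bounded away from zero.}

We keep the names $D$ and $H$ for their pullbacks to $X'$. Minimality gives $\delta_g<\delta_f$. By Lemma \ref{lem_nu}, we have $\nu\le n-e$ and $D^\nu H^{n-e-\nu}\cdot F>0$ for a general fibre $F$. Choose $a>0$ such that $aH-\pi^*A$ is linearly equivalent to an effective divisor. Since $f^*\sigma_*=\sigma_*f'^*$ on Weil divisors,
$$\lambda(f^{j*}\sigma_*\pi^*A)=\pi^*g^{j*}A\cdot D^\nu H^{n-\nu-1}\ge a^{1-e}(g^{j*}A\cdot A^{e-1})(D^\nu H^{n-e-\nu}\cdot F).$$
The number $g^{j*}A\cdot A^{e-1}$ is a positive integer, which proves the assertion.

\step3 {\it Every rational function whose divisor is supported on $\bigcup_jf^{-j}(\Supp R)$ is constant.}

Suppose not. Let $E$ be the algebraic closure in $k(X)$ of the field generated by these functions. Then $f^*E\subseteq E$, so Lemma \ref{lem_model} applies. Choose a transcendence basis of $E$ among these functions. The sum of their polar divisors on $Y$ is big, so a multiple of it is linearly equivalent to $A$ plus an effective divisor. Pull back by $\pi$ and push forward by $\sigma$. We find positive integers $b$ and $i_0$ such that
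\begin{equation}\label{eq_big}
b\sum_{i<i_0}f^{i*}R-\sigma_*\pi^*A\quad\text{is linearly equivalent to an effective divisor.}
\end{equation}
By Steps 1 and 2, this is possible only if $E=k(X)$. We may then take $Y=X'=X$ and $A=H$, and Step 1 gives
\begin{equation}\label{eq_decay}
0<\lambda(f^{j*}H)\to0.
\end{equation}
So $f^*$ has an eigenvalue of modulus less than $1$ on $\N^1(X)$. Choose a nef eigenvector $M$ with eigenvalue less than $1$, and put $\Gamma_j=f^j_*(H^{n-1})$. Then $M\cdot\Gamma_j\to0$ and $H\cdot\Gamma_j\to\infty$. By \eqref{eq_ram} and \eqref{eq_big}, there is $c>0$ such that, for large $j$,
$$-K_X\cdot\Gamma_j\ge b^{-1}H\cdot\Gamma_{j-i_0}-\deg K_X\ge c\,H\cdot\Gamma_j.$$
Lemma \ref{lem_bb} now yields a field to which Step 2 applies. The divisor $\sigma_*\pi^*A$ for that field is bounded above by a multiple of $H$, so Step 2 contradicts \eqref{eq_decay}.

\step4 By Lemma \ref{lem_cl}(1), there is a relation $\sum_{i=0}^ma_if^{i*}R\sim0$ with $a_i\in\Z$, $m\ge1$ and $a_m\ne0$. By Step 3 it is an equality of divisors. Hence $\Sigma=\bigcup_{i<m}f^{-i}(\Supp R)$ satisfies $f^{-1}(\Sigma)\subseteq\Sigma$. Equality follows by counting irreducible components.
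\end{proof}

\section{Totally invariant ramification}\label{sec_tir}

\begin{prop}\label{prop_group}
Let $(X,f)$ be a system with $\deg f>1$ and with no non-constant periodic rational function. Suppose that $\Supp R_f\subseteq\Sigma$ for a reduced divisor $\Sigma$ with $f^{-1}(\Sigma)=\Sigma$. Then, after passing to an iterate and a finite equivariant cover, there are a non-trivial connected commutative algebraic subgroup $G\subseteq\Aut(X)$ and an isogeny $\psi:G\to G$ such that
$$f\circ a=\psi(a)\circ f\qquad(a\in G).$$
The cover still has no non-constant periodic rational function.
\end{prop}

The proof occupies this section. If $R_f=0$, we take $\Sigma=\emptyset$. After iteration, each component of $\Sigma$ is $f^{-1}$-invariant.

\begin{setup}{\bf The self-embedding.}
Put $U=X\setminus(\Sigma\cup\Sing X)$. By purity, $f^{-1}(U)\to U$ is finite \'etale. In particular $f^{-1}(U)\subseteq U$, and its complement in $U$ has codimension at least $2$.

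Let $\Omega$ be the maximal extension of $k(X)$ unramified over $U$, so that $\Pi=\Gal(\Omega/k(X))$ is the \'etale fundamental group of $U$. Then $\Omega$ is also the maximal extension of $f^*k(X)$ unramified over the target copy of $U$. Hence $f^*$ extends to an automorphism $\theta$ of $\Omega$. The groups
$$\Pi_j=\theta^j\Pi\theta^{-j}=\Gal(\Omega/f^{j*}k(X))$$
increase with $j$, and $\varphi(x)=\theta^{-1}x\theta$ is an open self-embedding of $\Pi$. Write $\Pi=N\rtimes Q$ as in Theorem \ref{thm_reid}.

The intersection of all open subgroups of index at most $m$ is open and $\varphi$-stable. So every open subgroup contains a $\varphi$-stable one, whose fixed field defines a finite equivariant cover of $X$. A periodic function on such a cover is constant, because the coefficients of its minimal polynomial over $k(X)$ are periodic. The hypotheses of the proposition therefore pass to the cover, with $\Sigma$ replaced by its preimage.
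\end{setup}

\begin{cl}\label{cl_inf}
$N$ does not have finite exponent.
\end{cl}

\begin{proof}
Suppose first that $R_f\ne0$, so that $f^*P=qP$ with $q>1$ for a component $P$ of $\Sigma$. Let $w$ be a valuation of $\Omega$ above $P$, and let $I_j\subseteq\Pi_j$ be its inertia group. It is procyclic, and $[I_j:I_0]=q^j$. The valuation $w\circ\theta^j$ also lies above $P$, so $\theta^{-j}I_j\theta^j$ is conjugate to $I_0$ in $\Pi$. Thus $\varphi^j(I_0)$ is the subgroup of index $q^j$ in a conjugate of $I_0$. For a prime $\ell\mid q$, it follows that the $\ell$-part of $I_0$ is isomorphic to $\Z_\ell$ and lies in $N$.

Now let $R_f=0$, so that $U$ is the smooth locus of $X$, and suppose that $N$ has finite exponent $e$. Since $f^*$ multiplies the intersection form by $\deg f$, this degree is a product of $n$ eigenvalues of $f^*$ on $\N^1(X)$. They are not all units, so some prime $\ell$ divides $\det f^*$. We use cohomology with coefficients in $\Lambda=\Q_\ell/\Z_\ell$.

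For a profinite abelian group $A$ of exponent dividing $e$, the groups $H^1(A,\Lambda)$ and $H^2(A,\Lambda)$ are dual to the $\ell$-parts of $A$ and $\bigwedge^2A$, so they are killed by $e$. As $N$ is soluble, the Hochschild--Serre sequence and induction on the derived length show that a power of $e$ kills $H^1(N,\Lambda)$ and $H^2(N,\Lambda)$. The same sequence for $\Pi=N\rtimes Q$ then shows that some integer $e'>0$ kills the kernel of the restriction $H^2(\Pi,\Lambda)\to H^2(Q,\Lambda)$.

Let $\xi\in H^2(U,\Lambda)$ satisfy $f^{j*}\xi=0$ on $f^{-j}(U)$. It vanishes on a finite \'etale cover, so it lies in the subgroup $H^2(\Pi,\Lambda)$, and $\varphi^{j*}\xi=0$. Since $\varphi$ is an automorphism of $Q$, we get $\xi|_Q=0$. Therefore $e'\xi=0$.

Let $t>0$ kill the torsion of the N\'eron--Severi group of $X$, and let $m\ge1$. By Fitting's lemma modulo $\ell^m$, there are a Cartier divisor $M$ and an integer $j$ such that the numerical class of $M$ is not divisible by $\ell$, while that of $f^{j*}M$ is divisible by $\ell^m$. As $\Pic^0(X)$ is divisible, $tf^{j*}M\in\ell^m\Pic(X)$. Apply the previous paragraph to the Kummer class $\xi=c_1(tM)/\ell^m$. We obtain
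$$e't\,(M\cdot C)\equiv0\pmod{\ell^m}$$
for every complete curve $C\subseteq U$. By the Hodge index theorem, finitely many complete intersection curves in $U$ span $\N_1(X)$. Since $M$ is not divisible by $\ell$, these congruences bound $m$. This is a contradiction.
\end{proof}

Let $e$ be the exponent of the soluble factor in Theorem \ref{thm_reid}. The closed subgroup generated by the $e$-th powers in $N$ is open in the product of the Lie factors. By Claim \ref{cl_inf} it has a non-trivial Sylow subgroup $N_\ell$, for some prime $\ell$. This is a torsion-free nilpotent $\ell$-adic Lie group, normal in $\Pi$, and $\varphi(N_\ell)$ is open in it.

Let $Z\cong\Z_\ell^r$, with $r>0$, be the centre of $N_\ell$. Roots in $N_\ell$ are unique, so an element centralizing an open subgroup is central. Thus $\varphi(Z)\subseteq Z$. Conjugation gives a representation $\rho:\Pi\to\GL(Z\otimes\Q_\ell)$ with
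\begin{equation}\label{eq_rho}
\rho(\varphi(x))=\varphi|_Z\circ\rho(x)\circ(\varphi|_Z)^{-1}.
\end{equation}
From now on we keep $Z$ and $\rho$, and freely replace $\Pi$ by $\varphi$-stable open subgroups and $X,U,\Sigma$ by the corresponding covers. In particular, we may assume that the Zariski closure $\mathbf G$ of $\rho(\Pi)$ is connected.

\begin{cl}\label{cl_solv}
$\mathbf G$ is soluble.
\end{cl}

\begin{proof}
Suppose not, and let $\tau$ be the induced representation in the quotient of $\mathbf G$ by its radical. By \eqref{eq_rho}, the representation $\tau\circ\varphi$ differs from $\tau$ by an automorphism of this semisimple group.

Work over $\C$, embed $\Q_\ell$ in $\C$, and apply Theorem \ref{thm_cdy}. After shrinking $\Pi$ we get a dominant map $h:U\dashrightarrow Y$, defined in codimension one. Let $F$ be a component of a very general fibre of $h$. Then $\tau$, and hence $f^*\tau$, is trivial on a dense open subset of $F$. So $\tau$ has finite monodromy on a dense open subset of $f(F)$. A dominant morphism of normal varieties has image of finite index on fundamental groups, so bigness shows that $h(f(F))$ is a point.

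The algebraic closure of $\C(Y)$ in $\C(X)$ is therefore $f^*$-stable. Replace $Y$ by a resolution of its normalization in this field. It is still of log general type, $h$ is still defined in codimension one, and $f$ induces a dominant map $g:Y\dashrightarrow Y$.

Choose $m$ such that the space $W_0$ of logarithmic $m$-canonical forms on $Y$ defines a birational map, and put $W=\sum_{j\ge0}g^{j*}W_0$. The pullback $h^*W_0$ lies in the space of sections of the reflexive hull of $(\Omega_X^{\dim Y}(\log\Sigma))^{\otimes m}$. That space is finite-dimensional and $f^*$-stable, so $W$ is finite-dimensional. Logarithmic forms pull back to logarithmic forms. Hence every form in $W$ has a pole of order at most $m$ along every prime divisor on every smooth model of $Y$.

On the birational image of $Y$ in $\PP(W^\vee)$, the map $g$ is a linear automorphism. The Zariski closure of $\langle g^*\rangle$ in $\GL(W)$ acts on this image. Its action on $W$ is the pullback of forms, since this holds on a dense subgroup. If $g$ has infinite order, then some subgroup $\G_a$ or $\G_m$ acts non-trivially. So $Y$ is birational to $Y_0\times\PP^1$, with the subgroup translating or scaling the coordinate $z$ of $\PP^1$.

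Write the forms in $W$ as $u\,(dz\wedge\omega_0)^{\otimes m}$, for a fixed rational volume form $\omega_0$ on $Y_0$. As $W$ is finite-dimensional and invariant, $u$ is a polynomial in $z$ over $\C(Y_0)$ in the first case, and a Laurent polynomial in the second. The bound on the poles at $z=0$ and $z=\infty$ gives $u=0$ in the first case and $u\in z^{-m}\C(Y_0)$ in the second. Both contradict the birationality of the map defined by $W$.

So $g$ has finite order, and $X_\C$ has a non-constant periodic function.% Specializing gives one over $k$, a contradiction.
\end{proof}

\begin{cl}\label{cl_unip}
$\mathbf G$ is unipotent.
\end{cl}

\begin{proof}
Let $U$ and $f$ be defined over a finitely generated field $k_0$ with algebraic closure $k$. Conjugation by $\theta$ extends $\varphi$ to the arithmetic fundamental group $\Gal(\Omega/k_0(X))$. If $\varphi^j(x)\to1$, then the same is true of every conjugate of $x$ in this profinite group. So the group normalizes $N$ and $Z$, and $\rho$ extends to it.

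It follows that the finitely many diagonal characters of $\rho$ over $\overline\Q_\ell$ are permuted by the arithmetic fundamental group. After a finite extension of $k_0$, each of them is invariant and $U$ has a rational point. Each then extends to the arithmetic fundamental group, and has finite order by Theorem \ref{thm_kl}. Since $\mathbf G$ is connected, they are trivial.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_group}]
Let $Z'$ be the intersection of $Z$ with the centre of $\Pi$. It is infinite by Claim \ref{cl_unip}. It is $\varphi$-stable by \eqref{eq_rho}, since $\rho(\varphi(\Pi))$ is Zariski dense in $\mathbf G$.

The groups $Z_j=\theta^jZ'\theta^{-j}$ increase with $j$, and $Z_j$ is central in $\Pi_j\supseteq\Pi$. Thus $Z_j$ acts on $k(X)$ over $f^{j*}k(X)$. As $X$ is normal and $f^j$ is finite, we obtain finite abelian groups $G_j\subseteq\Aut(X)$ with
$$G_j\cong Z'/(Z'\cap\varphi^j(\Pi)),\qquad f^j\circ a=f^j\quad(a\in G_j).$$
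Their orders are unbounded, because $N\cap Q=1$. The identity $z\theta=\theta\cdot\theta^{-1}z\theta$ shows that each $a\in G_{j+1}$ satisfies $f\circ a=a'\circ f$ for some $a'\in G_j$.

Since $f^*$ is surjective on $\N^1(X)$, the infinite group $\bigcup_jG_j$ acts trivially on $\N^1(X)$. The stabilizer of an ample class in $\Aut(X)$ is an algebraic group of finite type. So the closure $\overline G$ of $\bigcup_jG_j$ is a commutative algebraic group of positive dimension.

The pairs $(a,a')\in\overline G\times\overline G$ with $f\circ a=a'\circ f$ form a closed subgroup. Its first projection is injective with dense image, hence an isomorphism. Its second projection has finite kernel. It is therefore the graph of an endomorphism $\psi$ with finite kernel, and we take for $G$ the identity component of $\overline G$.
\end{proof}

\section{Building blocks}

\begin{thm}\label{thm_blocks}
Every system $(X,f)$ with $\delta_f>1$ has a reduction $(Y,g)$ of one of the following types.
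\begin{itemize}
\item[(P)] $g$ is polarized.
\item[(A)] There is a morphism $\pi:Y\to B$ onto a projective variety, with $\pi\circ g=\pi$, whose generic fibre is an abelian variety. On this fibre $g$ is an isogeny whose minimal polynomial $p\in\Z[T]$ is irreducible and satisfies $|p(0)|>1$.
\item[(I)] $Y$ is smooth and $g$ is an automorphism.
\end{itemize}
In type {\rm(I)}, the number $\delta_f$ is a unit, and $\dim Y<\dim X$ if $\deg f>1$.
\end{thm}

\begin{proof}
An automorphism acts invertibly on the N\'eron--Severi lattice, and a reduction of the same dimension has degree a positive power of $\deg f$. This proves the last sentence.

We may assume that $(X,f)$ is minimal and has no reduction of type (P) or (I). By equivariant resolution of singularities, all its reductions have degree greater than $1$.

\step1 {\it A group action on the generic fibre.}

The periodic functions form a finitely generated subfield $E_0$ of $k(X)$, which is fixed pointwise by an iterate of $f$. That iterate acts with finite order on the algebraic closure of $E_0$ in $k(X)$, so $E_0$ is algebraically closed in $k(X)$. By Lemma \ref{lem_model} we may assume that there is a morphism $\pi:X\to B$ with $k(B)=E_0$ and $\pi\circ f=\pi$.

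The geometric generic fibre $F$ is a normal projective variety, and $\deg f|_F>1$. It has no non-constant periodic function, as one sees by expanding such a function in a basis of a finite extension of $E_0$. By Proposition \ref{prop_ram} for $X$, we can apply Proposition \ref{prop_group} to $F$.

The resulting cover is defined over a finite extension of $E_0$. Normalizing $X$ in its function field is a move (M2), and so is any further finite extension of $k(B)$. We shall make such extensions without comment. We may thus assume that $G\subseteq\Aut(F)$ and $f\circ a=\psi(a)\circ f$.

Choose $G$ of minimal positive dimension, allowing iteration. We claim that one of the following holds:
\begin{itemize}
\item $G=\G_a$;
\item $G=\G_m$;
\item $G$ is an abelian variety and the minimal polynomial $p$ of $\psi$ is irreducible.
\end{itemize}
The vector part and the maximal torus of $G$ are $\psi$-stable. On the former, $\psi$ is linear and has an eigenline. If $G$ is a torus, the normalized closures of its general orbits are toric varieties with one and the same fan, and $f$ induces finite morphisms between them which extend $\psi$. So $\psi$ permutes the rays of the fan, and an iterate preserves a subgroup $\G_m$. If $G$ is abelian, then $\Ker p(\psi)$ has positive dimension for every irreducible factor $p$ of the minimal polynomial. This proves the claim. In all three cases $G$ acts generically freely.

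\step2 {\it We have $\delta_\psi=\delta_f$, and $G$ is an abelian variety.}

The field $k(X)^G$ is $f^*$-stable and algebraically closed in $k(X)$. Let $(X',f')\to(Y,g)$ be its model from Lemma \ref{lem_model}. By minimality, $\delta_g<\delta_f$. The general fibres are birational to $G$-orbits, and $f^j$ maps one orbit to another by $\psi^j$ followed by a translation. The product formula gives $\delta_\psi=\delta_f$. This excludes $\G_a$.

Suppose that $G=\G_m$. After iteration, $\psi$ is the $q$-th power map with $q=\delta_f$. We have $k(X)=k(Y)(t)$ and $f^*t=ct^q$, with $c\in k(Y)$. The horizontal part $Z\ne0$ of the divisor of $t$ on $X'$ therefore satisfies $f'^*Z=qZ$. It is linearly equivalent to a difference of effective vertical divisors, each of which is bounded above by the pullback of an ample divisor on $Y$. As $\delta_g<q$, Lemma \ref{lem_cl}(2) shows that a multiple of $Z$ is the divisor of a function $u$. Then $f^*u=c'u^q$ with $c'\in k^\times$. So $u:X\dashrightarrow\PP^1$ gives a reduction of type (P), which we have excluded.

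\step3 {\it $F$ is a single $G$-orbit.}

The orbit map induces a $\psi$-equivariant homomorphism $G\to\Alb(F)$. It has finite kernel. Indeed, its dual is surjective, since composing it with $a\mapsto[a^*H-H]$ gives the polarization of $G$ defined by $H$. So $\Alb(F)$ has a nonzero equivariant quotient on which $p$ kills the linear part of the induced map. Let $A$ be such a quotient of minimal dimension. The dynamical degree of an isogeny is the largest squared modulus of a root of its minimal polynomial. Hence the map on $A$ has dynamical degree $\delta_\psi=\delta_f$.

The morphism $F\to A$ is surjective. Otherwise the quotient of its image by the connected stabilizer is a positive-dimensional variety of general type \cite[Theorem 10.9]{Uen75}. On this quotient $f$ acts with finite order, and we get a non-constant periodic function on $F$.

Apply Lemma \ref{lem_model} to the algebraic closure in $k(X)$ of the function field of $A$ over $k(B)$. The resulting system has dynamical degree $\delta_f$, so $F\to A$ is generically finite by minimality. The image of $G$ in $A$ is therefore nonzero, and it equals $A$ by the choice of $A$. Thus $\dim G\ge\dim F$, and $F$ is a $G$-torsor.

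Since $\delta_\psi>1$, we have $p(1)\ne0$. So $f|_F$ has a fixed point, and with this point as origin $f|_F=\psi$. Finally, $|p(0)|>1$ because $\deg f>1$. This is type (A).
\end{proof}

\section{Good reduction; Proofs of Theorems \ref{ThmA}, \ref{ThmB} and \ref{ThmC}}\label{sec_arith}

We write $K_{v,d}$ for the compositum of all extensions of $K_v$ of degree at most $d$. It is a finite extension of $K_v$.

\begin{prop}\label{prop_P}
A system of type {\rm(P)} over a number field satisfies local sAND.
\end{prop}

\begin{proof}
The set $Z_g$ consists of the preperiodic points \cite[Theorem 3.1]{MMSZ23}. For almost all $v$, the variety, the map, the ample divisor $A$ and the relation $g^*A\sim qA$ extend over the valuation ring of $K_v$. The canonical metric at $v$ is then a model metric. Its measure is supported on finitely many Berkovich points which reduce to generic points of the special fibre.

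If $Z_g(v,d)$ were dense, it would contain a generic sequence. By \cite[Theorem 3.7]{Yua08}, the Galois orbits of this sequence would equidistribute towards that measure. But they lie in the compact set $Y(K_{v,d})$, which does not meet its support.
\end{proof}

Type (A) requires two lemmas.

\begin{lem}\label{lem_tors}
Let $\psi$ be an isogeny of an abelian variety $A$ over a number field. If $\delta_\psi>1$ and the minimal polynomial of $\psi$ is irreducible, then $Z_\psi$ is the torsion subgroup of $A(\Kb)$.
\end{lem}

\begin{proof}
By \cite[Theorem 5.1]{MMSZ23}, the set $Z_\psi$ is the sum of the torsion subgroup and a proper $\psi$-invariant abelian subvariety $A'$. If $A'\ne0$, then $\psi|_{A'}$ has the same minimal polynomial as $\psi$, and so the same dynamical degree. Then $Z_{\psi|_{A'}}=A'(\Kb)$, which contradicts the same theorem for $A'$.
\end{proof}

\begin{lem}\label{lem_good}
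Let $A$ be an abelian variety over a finite extension $F$ of $K_v$. Let $\psi$ be an isogeny of $A$ with irreducible minimal polynomial $p$, where $|p(0)|>1$. Suppose that $\psi$ extends to an endomorphism of some proper flat model $\mathcal A$ of $A$ over the valuation ring of $F$. Then $A$ has potentially good reduction.
\end{lem}

\begin{proof}
Extending $F$, we may assume that $A$ has split semistable reduction, of toric rank $t$. By the Krull--Akizuki theorem, only finitely many valuations of the function field $F(A)$ are centred at generic points of the special fibre of $\mathcal A$. Let $\Omega$ be a complete algebraically closed field with value group $\R$ which extends one of them.

Raynaud uniformization (see \cite{BL91}) gives a surjective homomorphism
$$\tau:A(\Omega)\longrightarrow\R^t/\Lambda,$$
functorial in $A$, where $\Lambda$ is a lattice. The value $\tau(x)$ depends only on the Berkovich point of $A$ under $x$. The kernel of $\tau$ is an extension of the points of an abelian variety by $(\mathcal O_\Omega^\times)^t$, so it is divisible. As $\psi$ divides $p(0)$ in $\Z[\psi]$, it maps $\Ker\tau$ onto itself. The endomorphism $\overline\psi$ of $\R^t/\Lambda$ induced by $\psi$ is killed by $p$, and so has degree $|p(0)|^{t/\deg p}$.

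Let $S\subseteq A(\Omega)$ be the set of points which specialize to a generic point of the special fibre of $\mathcal A$. It is non-empty. Each of its points induces one of the finitely many valuations above, so $\tau(S)$ is finite. A point of the special fibre which is mapped to a generic point is itself generic, since a morphism cannot raise the dimension. Hence $\psi^{-1}(S)\subseteq S$.

Suppose that $\overline\psi(r)=\tau(x)$ with $x\in S$. Since $\psi$ is surjective on $\Ker\tau$, we can lift $r$ to a point $y$ with $\psi(y)=x$. Then $y\in S$. So the non-empty finite set $\tau(S)$ contains its preimage under $\overline\psi$. This forces $\deg\overline\psi=1$, and hence $t=0$.
\end{proof}

\begin{prop}\label{prop_A}
A system of type {\rm(A)} over a number field satisfies local sAND.
\end{prop}

\begin{proof}
Choose a dense open $B^\circ\subseteq B$ over which $Y$ is an abelian scheme and $g$ is an isogeny with $p(g)=0$. On every fibre over $B^\circ$ the dynamical degree is $\delta_g$. Extend $\pi$ and $g$ to projective schemes $\mathcal Y\to\mathcal B$ over $\mathcal O_K[1/m]$, where $3\mid m$. Fix $v\nmid m$ and $d$, and put $F=K_{v,d}$.

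Let $x\in Z_g(v,d)$ lie over $b\in B^\circ$. By Lemma \ref{lem_tors}, it gives a torsion point of $Y_b(F)$. Since $\mathcal B$ is proper, $b$ extends to an $\mathcal O_F$-point. The closure of $Y_b$ in the pullback of $\mathcal Y$ is a proper flat model to which $g$ extends. By Lemma \ref{lem_good} and \cite[Theorem 2, Corollary 3]{ST68}, the fibre $Y_b$ has good reduction over $F'=F(Y_b[3])$. The degree $[F':K_v]$ is bounded independently of $x$.

The order of the torsion subgroup of $Y_b(F')$ is now bounded independently of $x$. Indeed, the reduction has boundedly many rational points, by the Weil bound. The standard filtration of the kernel of reduction has successive quotients of bounded order, and its terms are torsion-free once the index exceeds the absolute ramification index of $F'$.

So there is an integer $e>0$ such that all these points $x$ lie in the kernel of multiplication by $e$ on $\pi^{-1}(B^\circ)$. This is a proper closed subset.
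\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmC}]
If $\delta_f=1$, then $Z_f$ is empty. Otherwise combine Theorem \ref{thm_blocks}, Propositions \ref{prop_P} and \ref{prop_A}, and Lemma \ref{lem_transfer}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmA}]
We may assume that $\delta_f>1$.

(1) Type (I) cannot occur in Theorem \ref{thm_blocks}, so the preceding proof applies without any assumption on automorphisms. If $f$ is int-amplified, then all eigenvalues of $f^*$ on $\N^1(X)$ have modulus greater than $1$ \cite[Theorem 1.1]{Men20}. They include the conjugates of $\delta_f$, so $\delta_f$ is not a unit.

(2) By Theorem \ref{ThmC} it suffices to treat an automorphism of a smooth surface. Outside a proper closed subset, the points of $Z_f$ are periodic \cite[Theorem 4.1]{MMSZ23}. At a place of good reduction, the periods of points of $X(K_{v,d})$ are bounded \cite{Fak01}. As $f$ has infinite order, these periodic points are not dense.

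(4) On a Mori dream space, an iterate of $f^*$ preserves each extremal ray of the rational polyhedral nef cone. So a power of $\delta_f$ is an integer, and (1) applies.

On a Hyperk\"ahler variety, the points of $Z_f$ outside a proper closed subset are periodic; see \cite{LS21} and the proof of \cite[Theorem 4.2]{MMSZ23}. We conclude as in (2).

If $X$ is $Q$-abelian, we may pass to an equivariant abelian cover, as in \cite[Corollary 5.9]{MMSZ23}. By \cite[Theorem 5.1]{MMSZ23}, after extending $K$, a translate of $Z_f$ by a rational point maps into the torsion subgroup of a nonzero quotient abelian variety. This quotient has only finitely many torsion points over $K_{v,d}$.

(3) After iteration there is an $f$-equivariant minimal model program ending in a $Q$-abelian variety $Y$, possibly a point \cite[Theorem 1.2]{MZ20}. A flip does not change the action on $\N^1$, and a contraction removes a single rational eigenvalue. So either $\delta_f$ is an integer or $\delta_f=\delta_{f|_Y}$. In the first case use (1). In the second use (4) and Lemma \ref{lem_transfer}.
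\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmB}]
In (1), let $T=Z_f\cap X(L)$. In (2), let $T=\{x\in X(L)\mid\alpha_f(x)\le a\}$ for a real number $a\ge1$. In both cases $f(T)\subseteq T$, and $f$ maps each irreducible component of the closure $\overline T$ into some component. As $f$ is finite, there is $s\ge0$ with $\overline T\subseteq f^{-s}(W)$, where $W$ is the union of the periodic components.

Let $V$ be one of these, say with $f^j(V)=V$, and put $\delta_V=\delta_{f^j|_V}^{1/j}\le\delta_f$. The set $T\cap V$ is dense in $V$.

In (1), suppose that $\delta_V=\delta_f$. Then $f^j|_V$ satisfies local sAND by Theorem \ref{ThmA}(1). Since $L$ is locally small, we can choose a non-exceptional place above which $L$ has bounded local degrees. It follows that $T\cap V$ is not dense, a contradiction. Thus $\delta_V<\delta_f$.

In (2), the map $f^j|_V$ is int-amplified, and the same argument gives $\delta_V\le a$.

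In both cases we have $\alpha_f\le\delta_V$ on $f^{-s}(V)$. Hence $f^{-s}(W)\cap X(L)\subseteq T$, and equality holds.
\end{proof}

\section{UBC vs sAND; Proof of Theorem \ref{ThmD}}

\begin{proof}[Proof of Theorem \ref{ThmD}]
A polarized family with positive-dimensional fibres has dynamical degree an integer greater than $1$. So the stated case of the relative sAND Conjecture implies UBC, by \cite[Theorem 1.8]{MMSZ23}.

Conversely, assume UBC, and let $f$ act over $S$ with $\delta_f$ not a unit. After normalization, Stein factorization and iteration, the geometric generic fibre is a system over $\overline{K(S)}$ with dynamical degree $\delta_f$. By Theorem \ref{thm_blocks}, it has a reduction of type (P) or (A).

The finitely many moves involved are defined over a dense open subset of a finite cover of $S$. Such a base change multiplies the degrees of points by a bounded factor. Applying the proof of Lemma \ref{lem_transfer} fibre by fibre, we are reduced to two cases. A polarized family is covered by \cite[Theorem 1.8]{MMSZ23}. In the other case we have an abelian fibration whose general fibres are as in Lemma \ref{lem_tors}. UBC implies uniform boundedness of torsion on abelian varieties \cite[Corollary 2.4]{Fak03}. So over a dense open subset of the base, the small points of degree at most $d$ are killed by one integer, and they are not dense.
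\end{proof}

\section{Further questions}

By Theorem \ref{ThmC}, Conjecture \ref{conj} is equivalent to its restriction to automorphisms of smooth projective varieties. This case includes Calabi--Yau manifolds. Our method does not reach it, since the group $N$ of Section \ref{sec_tir} is trivial when $\deg f=1$.

\begin{ques}
Does every automorphism of a smooth projective variety over a number field satisfy local sAND? Does this at least follow from KSC?
\end{ques}

\begin{thebibliography}{MMSZ23}

\bibitem[BL91]{BL91} S.~Bosch and W.~L\"utkebohmert, Degenerating abelian varieties, Topology \textbf{30} (1991), 653--698.

\bibitem[CDY22]{CDY22} B.~Cadorel, Y.~Deng and K.~Yamanoi, Hyperbolicity and fundamental groups of complex quasi-projective varieties, arXiv:2212.12225; see also Part II, arXiv:2512.15367.

\bibitem[CX08]{CX08} P.~L.~Clark and X.~Xarles, Local bounds for torsion points on abelian varieties, Canad. J. Math. \textbf{60} (2008), 532--555.

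\bibitem[DN11]{DN11} T.-C.~Dinh and V.-A.~Nguy\^en, Comparison of dynamical degrees for semi-conjugate meromorphic maps, Comment. Math. Helv. \textbf{86} (2011), 817--840.

\bibitem[Fak01]{Fak01} N.~Fakhruddin, Boundedness results for periodic points on algebraic varieties, Proc. Indian Acad. Sci. Math. Sci. \textbf{111} (2001), 173--178.

\bibitem[Fak03]{Fak03} N.~Fakhruddin, Questions on self maps of algebraic varieties, J. Ramanujan Math. Soc. \textbf{18} (2003), 109--122.

\bibitem[GW10]{GW10} H.~Gl\"ockner and G.~A.~Willis, Classification of the simple factors appearing in composition series of totally disconnected contraction groups, J. Reine Angew. Math. \textbf{643} (2010), 141--169.

\bibitem[KL81]{KL81} N.~M.~Katz and S.~Lang, Finiteness theorems in geometric classfield theory, Enseign. Math. \textbf{27} (1981), 285--319.

\bibitem[KS16]{KS16} S.~Kawaguchi and J.~H.~Silverman, On the dynamical and arithmetic degrees of rational self-maps of algebraic varieties, J. Reine Angew. Math. \textbf{713} (2016), 21--48.

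\bibitem[Kol96]{Kol96} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[Laz04]{Laz04} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem[LS21]{LS21} J.~Lesieutre and M.~Satriano, Canonical heights on hyper-K\"ahler varieties and the Kawaguchi--Silverman conjecture, Int. Math. Res. Not. (2021), no.~10, 7677--7714.

\bibitem[vL17]{vL17} W.~van Limbeek, Structure of normally and finitely non-co-Hopfian groups, arXiv:1710.02179.

\bibitem[MMSZ23]{MMSZ23} Y.~Matsuzawa, S.~Meng, T.~Shibata and D.-Q.~Zhang, Non-density of points of small arithmetic degrees, J. Geom. Anal. \textbf{33} (2023); arXiv:2002.10976.

\bibitem[Men20]{Men20} S.~Meng, Building blocks of amplified endomorphisms of normal projective varieties, Math. Z. \textbf{294} (2020), 1727--1747.

\bibitem[MZ18]{MZ18} S.~Meng and D.-Q.~Zhang, Building blocks of polarized endomorphisms of normal projective varieties, Adv. Math. \textbf{325} (2018), 243--273.

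\bibitem[MZ20]{MZ20} S.~Meng and D.-Q.~Zhang, Semi-group structure of all endomorphisms of a projective variety admitting a polarized endomorphism, Math. Res. Lett. \textbf{27} (2020), 523--549.

\bibitem[MZ23]{MZ23} S.~Meng and D.-Q.~Zhang, Structures theorems and applications of non-isomorphic surjective endomorphisms of smooth projective threefolds, arXiv:2309.07005.

\bibitem[MZg24]{MZg24} S.~Meng and G.~Zhong, Kawaguchi--Silverman conjecture for int-amplified endomorphism, arXiv:2408.00566.

\bibitem[MS94]{MS94} P.~Morton and J.~H.~Silverman, Rational periodic points of rational functions, Int. Math. Res. Not. (1994), no.~2, 97--110.

\bibitem[Nak10]{Nak10} N.~Nakayama, Intersection sheaves over normal schemes, J. Math. Soc. Japan \textbf{62} (2010), 487--595.

\bibitem[NZ09]{NZ09} N.~Nakayama and D.-Q.~Zhang, Building blocks of \'etale endomorphisms of complex projective manifolds, Proc. Lond. Math. Soc. \textbf{99} (2009), 725--756.

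\bibitem[Rei14]{Rei14} C.~D.~Reid, Endomorphisms of profinite groups, Groups Geom. Dyn. \textbf{8} (2014), 553--564; arXiv:1112.3916.

\bibitem[ST68]{ST68} J.-P.~Serre and J.~Tate, Good reduction of abelian varieties, Ann. of Math. \textbf{88} (1968), 492--517.

\bibitem[Tru20]{Tru20} T.~T.~Truong, Relative dynamical degrees of correspondences over a field of arbitrary characteristic, J. Reine Angew. Math. \textbf{758} (2020), 139--182.

\bibitem[Uen75]{Uen75} K.~Ueno, \emph{Classification theory of algebraic varieties and compact complex spaces}, Lecture Notes in Math. \textbf{439}, Springer, 1975.

\bibitem[Yua08]{Yua08} X.~Yuan, Big line bundles over arithmetic varieties, Invent. Math. \textbf{173} (2008), 603--649.

\end{thebibliography}

\end{document}
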